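\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{xcolor}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\definecolor{light-gray}{gray}{0.88}
\newcommand{\stored}[1]{\par\smallskip\noindent
\colorbox{light-gray}{\parbox{\dimexpr\linewidth-2\fboxsep}{#1}}\par\smallskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\chain}{\mathsf{chain}}
\newcommand{\GF}{G\setminus F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
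\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}

\title{Reachability and Approximate Distance Labeling\\ in Minor-Free Digraphs with Multiple Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for all fixed $h$, $k$ and $\eps>0$, the vertices of a weighted $K_h$-minor-free digraph $G$ have labels of size $\tilde O(1)$ with the following property. The labels of $s$, $t$ and any set $F$ of at most $k$ failed vertices yield, in $\tilde O(1)$ time, a $(1+\eps)$-approximation of the $s$-to-$t$ distance in $\GF$. In particular, they determine whether $s$ reaches $t$. The best earlier scheme handles one failure in a planar digraph [STOC'25].
\end{abstract}

\section{Introduction}

A \emph{labeling scheme} gives each vertex of a graph a short string, and answers a query from the strings of the vertices that the query mentions. Storing all the strings together gives an \emph{oracle}. We study queries about reachability and distances in a directed graph from which a few vertices have been removed. Throughout, $\tilde O(\cdot)$ hides factors polylogarithmic in the number of vertices $n$ and the largest edge length $W$.

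\paragraph{Oracles and labels without failures.}
General digraphs require reachability labels of $\Omega(n)$ bits, as counting bipartite digraphs shows. For planar digraphs, Thorup~\cite{Thorup} obtained labels of size $\tilde O(1)$, both for reachability and for $(1+\eps)$-approximate distances. Holm et al.~\cite{HRT} later gave a reachability oracle with linear space and constant query time. Abraham and Gavoille~\cite{AG} extended approximate distance labels to \emph{undirected} graphs that exclude a fixed minor. For minor-free \emph{digraphs}, the separator theorem~\cite{AST} gives labels of size $\tilde O(\sqrt n)$, and methods based on VC dimension give oracles with logarithmic query time and slightly subquadratic space~\cite{LW,KZ}.

\paragraph{Fault-tolerant oracles.}
A fault-tolerant query consists of two vertices $s,t$ and a set $F$ of failed vertices, and asks about $s$-to-$t$ paths in $\GF$. In planar digraphs with one failure, Baswana et al.~\cite{BLM} gave a near-optimal oracle for distances from a fixed source, and Italiano et al.~\cite{IKP} gave a near-optimal oracle for reachability between all pairs. The exact distance oracles of Charalampopoulos et al.~\cite{CMT} allow several failures, with a polynomial tradeoff between space and query time. One can also treat failures as updates to a dynamic structure. The recent reachability structures of Karczmarz and W{\l}odarczyk~\cite{KW} take $O(n^{0.664})$ amortized time per operation in planar digraphs, and $n^{1-\Omega(1/h^2)}$ time in $K_h$-minor-free digraphs.

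\paragraph{Fault-tolerant labeling.}
In undirected graphs, labels can tolerate many failures. Abraham et al.~\cite{ACG} achieve stretch $1+\eps$ with size $\tilde O(1)$ in planar graphs, and constant stretch is possible in general graphs with larger labels~\cite{HLRS,Long}. In planar digraphs, Bar-Natan et al.~\cite{BCGMW} gave exact distance labels of size $\tilde O(n^{2/3})$ for one failure. Chechik, Mozes and Weimann~\cite{CMW} showed that size $\tilde O(1)$ suffices for reachability with one failure. They named three further goals: approximate distances, multiple failures, and graph families beyond planar graphs. Boneh et al.~\cite{Boneh} reached the first goal, again for one failure in a planar digraph, and stated their belief that the other two can be reached as well.

\paragraph{Our results.}
We reach the three goals together. A digraph is \emph{$K_h$-minor-free} if its underlying undirected graph is.

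\begin{theorem}\label{thm:dist}
Let $G$ be an $n$-vertex $K_h$-minor-free digraph with edge lengths in $\{1,\dots,W\}$, let $k\ge1$, and let $0<\eps\le1$. The vertices of $G$ have labels of
\[
\big(hk\log(nW)/\eps\big)^{O(k^3/\eps)}
\]
bits with the following property. From the labels of $s$, $t$ and the vertices of any set $F$ with $|F|\le k$, one can compute a value between $\dist_{\GF}(s,t)$ and $(1+\eps)\dist_{\GF}(s,t)$. The query time obeys the same bound as the label size.
\end{theorem}

\begin{theorem}\label{thm:reach}
If one only asks whether $s$ reaches $t$ in $\GF$, then the label size and the query time are $(hk\log n)^{O(k^2)}$.
\end{theorem}

Both schemes are deterministic, and can be constructed in polynomial time for fixed $k$ and $\eps$. For fixed $h,k,\eps$ they give oracles with $\tilde O(n)$ space and $\tilde O(1)$ query time. They also handle failed edges: give each edge a subdivision vertex, which creates no $K_h$ minor when $h\ge4$. Among minor-closed classes, the only one not covered is the class of all graphs, where short labels do not exist.

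The exponent of the logarithm grows with $k$ and with $1/\eps$, and we do not know whether this is necessary. For one failure in a planar digraph, the labels of~\cite{Boneh} depend polynomially on $1/\eps$, so they remain preferable when $\eps$ tends to zero.

The schemes of~\cite{CMW,Boneh} use the embedding to find separators made of directed paths, and to determine how a path can get around the failed vertex. We have no embedding, and a path may have to get around several failed vertices in any order. Our approach is to \emph{remove the failures one at a time}. Suppose that a shortest $s$-to-$t$ path $R$ in $\GF$ can be cut at vertices known to the labels of $F$, so that each part lies in one of $\tilde O(1)$ fixed induced subgraphs, and this subgraph omits some vertex of $F$. Then labels for $k-1$ failures in these subgraphs answer the query.

If $R$ has few vertices, random subgraphs will do, as in the work of Weimann and Yuster~\cite{WY}. In general $R$ is long. We therefore construct a family of vertex sets in which each vertex appears $\tilde O(1)$ times. We show that after a slight rerouting, each part of $R$ is covered by \emph{constantly many} of these sets, all of which omit the same failed vertex. The sets can then be sampled in place of single vertices. The rerouting has two steps. The first confines $R$ to a few such sets together with one short path $P$ through a failed vertex (Claim~\ref{cl:confine}). The second controls how $R$ visits $P$ (Claim~\ref{cl:reroute}). Neither step uses the excluded minor, which enters only through the decomposition of Section~\ref{sec:prelim}.

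Several ingredients come from earlier work. Distance scales, and the comparison of the first and last reachable vertices on a directed path, are due to Thorup~\cite{Thorup}. The reduction to a vertex-to-path labeling, and the distinction between failures on and off the path, follow~\cite{CMW,Boneh}. Answering a query in a small graph on vertices stored by the failures follows~\cite{ACG}. Our decomposition adapts the separator argument of Plotkin, Rao and Smith~\cite{PRS} to the intersection graph of a family of paths. Filtser et al.~\cite{FKLL} give a closely related adaptation for induced-minor-free graphs. Bounding the work at a vertex by the number of times its distance drops substantially is an idea used by Bernstein~\cite{Bernstein}. We replace sampling by hashing, as Karthik and Parter~\cite{KP} do. All the statements we need are proved below.

\section{Preliminaries}\label{sec:prelim}

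All digraphs in this paper are $K_h$-minor-free, have at most $n$ vertices (where $n\ge2$), and have edge lengths in $\{1,\dots,W\}$. These properties are preserved by taking induced subgraphs and by reversing all edges. Paths are directed and simple, and a single vertex is a path. We write $|R|$ for the length of a path or walk $R$, and $R[u,v]$ for the subpath of a path $R$ from $u$ to $v$. We often identify a path with its vertex set, and say that two sets \emph{meet} if they share a vertex. The \emph{overlap} of a family of vertex sets is the largest number of members that contain one vertex. Logarithms are in base $2$.

Fix an integer $q\ge1$, and let $k\ge 0$ be the bound on the number of failures. Put
\[
\delta=1/q,\qquad L=\lceil\log n\rceil+1,\qquad \lambda=hq(k+1)\lceil\log(2nW)\rceil .
\]
All constants hidden by $O(\cdot)$ are absolute.

A \emph{scale} is a power of two $D$ with $1\le D\le nW$. Every finite nonzero distance lies in $[D,2D)$ for some scale $D$. A path is \emph{$D$-short} if its length is at most $\delta D/(2kL+1)$. By repeatedly removing a maximal $D$-short prefix, we can partition the vertices of a path of length at most $3D$ into at most $3q(2kL+1)+1=\lambda^{O(1)}$ $D$-short subpaths.

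\paragraph{The two labelings.}
We construct two kinds of labels together. In both, a query includes the labels of a set $F$ of at most $k$ vertices. Labels contain vertex identities, so we may assume that $s,t\notin F$.

A \emph{primary labeling with stretch $\alpha$} receives also the labels of $s$ and $t$. It returns a value between $\dist_{\GF}(s,t)$ and $\alpha\cdot\dist_{\GF}(s,t)$.

In a \emph{secondary labeling with stretch $\beta$}, some vertices of $G$ are designated in advance as \emph{targets}, and are given distinct \emph{positions} in $\{1,\dots,n\}$. We write $p_j$ for the target at position $j$, if there is one. From the labels of $s$ and $F$, the labeling returns a list of pairs $(i,\ell)$, with $\ell$ finite, such that:
\begin{enumerate}[(S1)]
\item every listed pair satisfies $\dist_{\GF}(s,p_i)\le \ell$;
\item for every target $p_j$ reachable from $s$ in $\GF$, some listed pair satisfies $i\le j$ and $\ell\le\beta\cdot\dist_{\GF}(s,p_j)$.
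\end{enumerate}
The \emph{cost} of a labeling is the larger of its label size in bits and its query time.

\begin{theorem}\label{thm:main}
For every $k\ge0$, there are a primary labeling with stretch $\alpha_k=(1+\delta)^{4k+2}$ and a secondary labeling with stretch $\beta_k=(1+\delta)^{4k+1}$ that tolerate $k$ failures and have cost $\lambda^{O(1+k^2q)}$.
\end{theorem}

Theorem~\ref{thm:dist} follows by taking $q=\lceil(8k+4)/\eps\rceil$, since then $\alpha_k\le e^{\eps/2}\le1+\eps$. Theorem~\ref{thm:reach} follows by taking $q=W=1$ and testing whether the answer is finite.

The proof of Theorem~\ref{thm:main} is by induction on $k$. Section~\ref{sec:secondary} builds the secondary labeling for $k$ failures from the two labelings for $k-1$ failures. Section~\ref{sec:primary} builds the primary labeling for $k$ failures from the secondary labeling for $k$ failures and the primary labeling for $k-1$ failures. For $k=0$, no labeling for $k-1$ failures is used. The contents of the labels are shown in gray. A label taken from a recursive instance is always tagged with an identifier of that instance. Identifiers and numbers take $\lambda^{O(1)}$ bits each.

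\paragraph{The decomposition.}
The next lemma replaces the recursive decomposition of a planar graph. It applies to an arbitrary family of paths, and depends only polylogarithmically on their number. This will allow us to apply it to the answers to all queries at once.

\begin{lemma}\label{lem:decomp}
Let $\cR$ be a family of $N\ge1$ paths in $G$. There is a collection of pairs $(C,Q)$, with $Q\in\cR$ and $Q\subseteq C\subseteq V(G)$, such that:
\begin{enumerate}[(i)]
\item for every $R\in\cR$, there is a pair $(C,Q)$ such that $R\subseteq C$ and $R$ meets $Q$;
\item every vertex belongs to $C$ for $O(h^2\log^4(2N))$ pairs $(C,Q)$.
\end{enumerate}
\end{lemma}

Edge directions play no role in the proof. The \emph{components} of a family of paths are the components of its intersection graph, in which two paths are adjacent if they meet. We first find a single separator.

\begin{claim}\label{cl:sep}
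Let $\cA$ be a family of $N\ge1$ paths in $G$, and let $\ell\ge1$ be an integer. There are $\cQ,\cX\subseteq\cA$ with $|\cQ|=O(h^2\ell\log(2N))$ and $|\cX|\le N/\ell$ such that the following holds. After deleting from $\cA$ the paths of $\cX$ and all paths that meet a path of $\cQ$, every component has at most $N/2$ paths.
\end{claim}

\begin{proof}
We may assume that $\cA$ has a component with more than $N/2$ paths. We maintain a connected family $\cB$ of more than $N/2$ \emph{live} paths, initially this component. We also maintain the family $\cX$ and a list of disjoint vertex sets $X_1,\dots,X_r$, both initially empty. The invariants are:
\begin{enumerate}[(a)]
\item each $X_i$ is connected in $G$ and is covered by $O(h\ell\log(2N))$ paths of $\cA$, and every two of these sets are joined by an edge;
\item no live path meets any $X_i$;
\item every path of $\cA\setminus(\cB\cup\cX)$ that meets a live path also meets some $X_i$.
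\end{enumerate}
Since $G$ is $K_h$-minor-free, (a) implies $r<h$.

A round proceeds as follows. Let $U$ be the union of the live paths. A \emph{link} for $X_i$ is a subpath of a path of $\cA$ that has one end in $U$, the other end in $X_i$, and no further vertex in $X_1\cup\dots\cup X_r$. Remove from the list every set that has no link. This preserves (c). Indeed, a path as in (c) contains a vertex of $U$, and its subpath from there to a nearest vertex of $X_1\cup\dots\cup X_r$ is a link.

Next, run a breadth-first search in the intersection graph of $\cB$ from any live path, with layers $\cL_0,\dots,\cL_\rho$. There are two cases.

Suppose that $\rho\le2\ell\log N+1$. For each $X_i$, choose a link, a live path containing the end of this link in $U$, and the branch of the search tree leading to this live path. Let $X_{r+1}$ consist of the root path, the paths on the chosen branches, and the chosen links without their ends in the sets $X_i$. This set is connected, is disjoint from each $X_i$, and is joined to each $X_i$ by an edge. It is covered by at most $1+r(\rho+1)$ paths. Append it to the list, and let $\cB'$ consist of the live paths that do not meet it.

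Suppose instead that $\rho>2\ell\log N+1$. Let $a_i$ and $b_i$ be the numbers of paths in the layers before and after $\cL_i$. Some $1\le i<\rho$ satisfies $|\cL_i|\le\min\{a_i,b_i\}/\ell$. Otherwise, each such index has $a_{i+1}>(1+1/\ell)a_i$ or $b_{i-1}>(1+1/\ell)b_i$. As $(1+1/\ell)^\ell\ge2$, each alternative holds for at most $\ell\log N$ indices, which contradicts the bound on $\rho$. Add this layer $\cL_i$ to $\cX$, and let $\cB'=\cB\setminus\cL_i$.

In both cases $\cB'$ is a proper subfamily of $\cB$, and every path of $\cB\setminus\cB'$ lies in $\cX$ or meets a set on the list. If $\cB'$ has a component with more than $N/2$ paths, we make that component the new $\cB$. The invariants then hold, and we start another round. Otherwise we stop, and let $\cQ$ consist of the paths that cover the sets on the list.

Consider the paths that survive the deletion in the claim, and let $\cB$ be the last live family. A surviving path is in $\cB'$ or outside $\cB$. By (c), a surviving path outside $\cB$ meets no path of $\cB$. Hence every surviving component lies inside a component of $\cB'$ or inside $\cA\setminus\cB$, and has at most $N/2$ paths.

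Finally, charge each layer added to $\cX$ to the paths on its smaller side, at most $1/\ell$ per path. That side has at most $N/2$ paths, so none of them is live in a later round. Thus $|\cX|\le N/\ell$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Let $\ell=2\lceil\log(2N)\rceil$. To process a nonempty family $\cA$, apply Claim~\ref{cl:sep}. Output $(C,Q)$ for each $Q\in\cQ$, where $C$ is the union of the paths of $\cA$. Set the paths of $\cX$ aside, and process each surviving component recursively.

Start with $\cA=\cR$. There are at most $\ell/2$ levels of recursion, and different families on the same level are vertex-disjoint. Hence each vertex belongs to $C$ for $O(h^2\log^3(2N))$ pairs. Each level sets aside at most a $1/\ell$ fraction of $\cR$, so at most half of $\cR$ is set aside. Every other path satisfies (i). Repeat the whole procedure on the paths set aside. After $O(\log(2N))$ repetitions none remain.
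\end{proof}

\section{The Labeling}\label{sec:primary}

We now describe the primary labeling for $k$ failures. For every query $(s,t,F)$ with $0<\dist_{\GF}(s,t)<\infty$, fix a shortest $s$-to-$t$ path in $\GF$, called its \emph{replacement path}. There are at most $(n+1)^{k+2}$ queries.

For each scale $D$, apply Lemma~\ref{lem:decomp} to the replacement paths whose lengths lie in $[D,2D)$. For every resulting pair $(C,Q)$, partition $Q$ into $\lambda^{O(1)}$ $D$-short subpaths $P$. We call each triple $(D,C,P)$ so obtained a \emph{piece}, and say that a vertex belongs to the piece if it belongs to $C$. Each vertex belongs to $\lambda^{O(1)}$ pieces.

The query algorithm returns $0$ if $s=t$. Otherwise it computes several upper bounds on $\dist_{\GF}(s,t)$ and returns the smallest, or $\infty$ if there are none. It remains to ensure that one of them is good when the distance is finite. Let $R$ be the replacement path. By Lemma~\ref{lem:decomp}, there is a piece $(D,C,P)$ such that
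\[
D\le|R|<2D,\qquad R\subseteq C,\qquad R\text{ meets }P .
\]
We distinguish two cases, according to whether $P$ contains a failed vertex.

\subsection{When $F\cap P=\emptyset$}

For a piece $(D,C,P)$, write $P=(p_1,\dots,p_m)$. Construct two secondary labelings for $k$ failures. The \emph{forward} one is for $G[C]$, with targets $p_1,\dots,p_m$ in this order. The \emph{backward} one is for the reverse of $G[C]$, with the same targets in the opposite order. We refer to the targets of both by their indices on $P$.

\stored{For every piece $(D,C,P)$ containing $v$, the vertex $v$ stores its forward and backward labels, the length $|P|$, and whether $v\in P$.}

The query algorithm considers every piece with $s,t\in C$ and $F\cap P=\emptyset$. It queries the forward labeling with $s$ and $F\cap C$, and the backward labeling with $t$ and $F\cap C$. For every forward pair $(i,\ell)$ and backward pair $(i',\ell')$ with $i\le i'$, it records
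\[
\ell+|P|+\ell'.
\]
This is an upper bound on $\dist_{\GF}(s,t)$, by (S1) and because $P[p_i,p_{i'}]$ avoids $F$.

Suppose that the piece of $R$ has $F\cap P=\emptyset$, and let $p_j$ be a vertex of $R$. By (S2), there are pairs with $i\le j\le i'$, $\ell\le\beta_k|R[s,p_j]|$ and $\ell'\le\beta_k|R[p_j,t]|$. Since $|P|\le\delta D\le\delta|R|$, the recorded value is at most $(1+\delta)\beta_k|R|=\alpha_k|R|$.

\subsection{When $F\cap P\neq\emptyset$}\label{sec:onP}

Here $k\ge1$. We use the following lemma, which is proved in Section~\ref{sec:known}. It is stated in a form that will also serve the secondary labeling.

\begin{lemma}\label{lem:bypass}
Let $k\ge1$. Let $\cS$ be a family of vertex sets and $\cP$ a family of paths in $G$, both of overlap $\lambda^{O(1)}$. There are a family $\cZ$ of $\lambda^{O(kq)}$ vertex sets and, for every vertex $v$, a set $\Pi(v)$ of $\lambda^{O(1)}$ vertices, with the following property.

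Let $|F|\le k$, let $f\in F$, and let $P\in\cP$ contain $f$. Let $R$ be a path in $\GF$ that is covered by $P$ together with at most $2k+2$ sets of $\cS$ that do not contain $f$. Then there are paths $R_1,\dots,R_r$ in $\GF$, whose concatenation is a walk with the same start and end as $R$, such that:
\begin{enumerate}[(i)]
\item for $i<r$, the last vertex of $R_i$ belongs to $\Pi(F)=\bigcup_{g\in F}\Pi(g)$;
\item each $R_i$ is contained in some $Z\in\cZ$ with $f\notin Z$;
\item $\sum_i|R_i|\le(1+\delta)|R|+(2kL+1)|P|$.
\end{enumerate}
\end{lemma}

We call the vertices of $\Pi(v)$ the \emph{portals} of $v$. Apply the lemma with $\cS$ consisting of the sets $C\setminus P$ and $\cP$ consisting of the paths $P$, over all pieces $(D,C,P)$. For each $Z\in\cZ$, construct the primary labeling of $G[Z]$ for $k-1$ failures.

\stored{For every $u\in\{v\}\cup\Pi(v)$ and every $Z\in\cZ$ containing $u$, the vertex $v$ stores the identity of $u$ and the primary label of $u$ in $G[Z]$.}

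From these labels the query algorithm builds a \emph{sketch graph} on the vertex set $(\{s,t\}\cup\Pi(F))\setminus F$. Call a set $Z\in\cZ$ \emph{usable} if $|F\cap Z|\le k-1$. For every usable $Z$ and every two sketch vertices $u,v\in Z$, query the labeling of $G[Z]$ with $u$, $v$ and $F\cap Z$. If the answer is finite, add an edge from $u$ to $v$ of that length. All the required labels are available. The sketch graph has two properties:
\begin{enumerate}[(K1)]
\item the length of an edge from $u$ to $v$ is at least $\dist_{\GF}(u,v)$;
\item if a path $R'$ in $\GF$ leads from one sketch vertex to another and lies in a usable set, then there is an edge from its start to its end of length at most $\alpha_{k-1}|R'|$.
\end{enumerate}
The algorithm records the $s$-to-$t$ distance in the sketch graph. By (K1), this is an upper bound on $\dist_{\GF}(s,t)$.

Suppose that the piece of $R$ has a vertex $f\in F\cap P$. Then $R$ is covered by $P$ and the set $C\setminus P$, which does not contain $f$. Lemma~\ref{lem:bypass} applies. As $P$ is $D$-short, it gives paths of total length at most $(1+\delta)|R|+\delta D\le(1+\delta)^2|R|$. Their ends are sketch vertices, and each lies in a set that omits $f$ and is therefore usable. By (K2), the recorded value is at most $(1+\delta)^2\alpha_{k-1}|R|\le\alpha_k|R|$.

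This completes the primary labeling. Let $A_k$ and $B_k$ denote the costs of the primary and secondary labelings for $k$ failures. Counting stored labels and recursive queries gives
\begin{equation}\label{eq:A}
A_0\le\lambda^{O(1)}B_0^{\,2},\qquad A_k\le\lambda^{O(1)}B_k+\lambda^{O(kq)}A_{k-1}\quad(k\ge1).
\end{equation}
For the query time when $k\ge1$, we do not enumerate all combinations of a forward and a backward pair. We first keep only the smallest $\ell$ for each index, sort the two lists, and find the best combination by one scan. Each index has $O(\log n)$ bits, so this takes time $\lambda^{O(1)}B_k$.

\section{When the Targets Are Known in Advance}\label{sec:secondary}

This section constructs the secondary labeling for $k$ failures. We first define a family of shortest-path forests, and show that a nearly optimal answer to any query is confined to a few parts of them. Lemma~\ref{lem:bypass} then removes one failure.

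\subsection{An auxiliary family of forests}

We group the targets as in a Fenwick tree~\cite{Fenwick}. For $1\le i\le n$, let $i^-$ be obtained from $i$ by clearing its lowest nonzero bit. Let $I_i$ be the set of targets with positions in $(i^-,i]$. Let $\chain(i)$ consist of the positive numbers among $i,i^-,(i^-)^-,\dots$, and let $\nu(i)=|\chain(i)|\le L$. The sets $I_{i'}$ with $i'\in\chain(i)$ partition the targets with positions at most $i$. If $i'\in\chain(i)$, then $\chain(i')$ consists of the elements of $\chain(i)$ that are at most $i'$.

Fix a scale $D$, and put $\gamma=\delta D/L$. Define
\begin{align*}
\varphi_i(v)&=\dist_G(v,I_i)+\nu(i)\gamma,\\
T_i&=\{v:\ \varphi_i(v)\le3D,\text{ and }\varphi_i(v)<\varphi_{i'}(v)\text{ for all }i'\in\chain(i)\setminus\{i\}\},
\end{align*}
where the distance to the empty set is infinite. If $u$ lies on a shortest path in $G$ from $v$ to $I_i$, then the triangle inequality gives
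\begin{equation}\label{eq:lip}
\varphi_i(u)=\varphi_i(v)-\dist_G(v,u),\qquad
\varphi_{i'}(u)\ge\varphi_{i'}(v)-\dist_G(v,u)\quad\text{for every }i'.
\end{equation}
In particular, $v\in T_i$ implies $u\in T_i$. Let every $v\in T_i\setminus I_i$ choose the first edge of a shortest path to $I_i$. These edges make $T_i$ a forest directed towards its roots, which are targets in $I_i$. The \emph{forest path} of $v$ in $T_i$ is the path from $v$ to its root. Its length is $\dist_G(v,I_i)\le3D$.

\begin{claim}\label{cl:overlap}
For each scale, every vertex belongs to at most $L(3qL+1)$ forests $T_i$.
\end{claim}

\begin{proof}
Suppose that $v\in T_i$. Every $i'\in\chain(i)\setminus\{i\}$ has $\nu(i')\le\nu(i)-1$, so $\dist_G(v,I_i)+\gamma<\dist_G(v,I_{i'})$. Thus $v$ is closer to $I_i$, by more than $\gamma$, than to every target with position at most $i^-$.

Consider the indices $i$ with $v\in T_i$ that have a given lowest nonzero bit. Their intervals $(i^-,i]$ are disjoint. Taken in increasing order of $i$, the values $\dist_G(v,I_i)$ therefore drop by more than $\gamma$ at every step. They lie in $[0,3D]$, so there are at most $3D/\gamma+1=3qL+1$ of them. There are at most $L$ choices for the bit.
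\end{proof}

Decompose each forest into heavy paths~\cite{ST}. That is, for every vertex with children, call the edge from one child with a largest subtree \emph{heavy}, and call all other edges \emph{light}. The maximal paths of heavy edges, including single vertices, partition the forest. The \emph{depth} of a vertex is the number of light edges on its forest path. It is less than $L$, and is the same for all vertices of a heavy path. The forest path of a vertex of depth at least $d$ meets exactly one heavy path of depth $d$.

Let $T_i^{<d}$ be the set of vertices of $T_i$ of depth less than $d$. For a heavy path $Q$ of $T_i$, let $U_Q$ be the set of vertices of $T_i$ whose forest path meets $Q$. Partition each heavy path into $\lambda^{O(1)}$ $D$-short subpaths. Over all scales and all $i$, define the following two families.
\begin{itemize}
\item $\cP$ consists of these subpaths and of all single-vertex paths.
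\item $\cS$ consists of the sets $T_i$, the sets $T_i^{<d}$ for $0\le d<L$, the sets $U_Q$, and the sets $U_Q\setminus P$ for each of the subpaths $P$ of $Q$.
\end{itemize}
A vertex lies in at most $L$ sets $U_Q$ of one forest. By Claim~\ref{cl:overlap}, both families have overlap $\lambda^{O(1)}$.

\begin{claim}\label{cl:confine}
Let $|F|\le k$, and let $p_j$ be a target with $D\le\dist_{\GF}(s,p_j)<2D$. There is a path $R$ in $\GF$ from $s$ to a target with position at most $j$, of length at most $(1+\delta)\dist_{\GF}(s,p_j)$, such that:
\begin{enumerate}[(i)]
\item if $F=\emptyset$, then $R$ is a forest path;
\item if $F\ne\emptyset$, then there are $f\in F$ and a $D$-short path $P\in\cP$ containing $f$, such that $R$ is covered by $P$ and at most $2k+2$ sets of $\cS$ that do not contain $f$.
\end{enumerate}
\end{claim}

\begin{proof}
We use the forests of scale $D$. Consider the pairs $(b,R)$ in which $b\in\chain(j)$ and $R$ is a walk in $\GF$ from $s$ to $I_b$. Choose one that minimizes $|R|+\nu(b)\gamma$, and subject to this minimizes $b$. Then $R$ is a path, and
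\[
|R|+\nu(b)\gamma\le\dist_{\GF}(s,p_j)+L\gamma=\dist_{\GF}(s,p_j)+\delta D<3D .
\]
So $R$ has the required end and length.

If $\min_{i\in\chain(b)}\varphi_i(v)\le3D$, define the \emph{owner} of $v$ to be the smallest index in $\chain(b)$ that attains this minimum. Every vertex of $R$ and every vertex of $T_b$ has an owner. If $v$ has owner $a$, then:
\begin{enumerate}[(O1)]
\item $v\in T_a$, and $v\notin T_i$ for every $i\in\chain(b)$ with $i>a$;
\item every vertex on the forest path of $v$ in $T_a$ has owner $a$.
\end{enumerate}
Property (O1) follows from the definition of the forests, and (O2) follows from~\eqref{eq:lip}. Call a vertex with owner $a$ \emph{blocked} if its forest path in $T_a$ meets $F$.

Suppose that $R$ has an unblocked vertex. Let $z$ be the first one, and let $b'\le b$ be its owner. Follow $R$ up to $z$, and then the forest path of $z$ in $T_{b'}$. This is a walk $R'$ in $\GF$ from $s$ to $I_{b'}$, and
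\[
|R'|+\nu(b')\gamma=|R[s,z]|+\varphi_{b'}(z)\le|R[s,z]|+\varphi_b(z)\le|R|+\nu(b)\gamma .
\]
By the choice of $(b,R)$, we have $b'=b$, and $R'$ is a path of the same length as $R$. Replace $R$ by $R'$. Whether or not $z$ exists, $R$ now consists of a possibly empty sequence of blocked vertices, followed by a possibly empty forest path of $T_b$. We call the latter the \emph{tail}.

If no vertex of $F$ has an owner, then by (O2) no vertex is blocked, so $R$ is a forest path of $T_b$. This proves (i). It also proves (ii) in this case: $T_b$ contains no vertex of $F$, so we may take any $f\in F$, the single-vertex path $P=(f)$, and the set $T_b$.

Otherwise, let $a$ be the smallest owner of a vertex of $F$. Among the vertices of $F$ with owner $a$, let $f$ have the smallest depth in $T_a$, and call this depth $d$. Let $Q_f$ be the heavy path of $T_a$ containing $f$, and let $P\in\cP$ be the subpath of $Q_f$ containing $f$. We cover $R$ in two steps.

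First take the sets $T_i$, where $i>a$ and $i$ is either $b$ or the owner of a vertex of $F$. There are at most $k$ of them, and by (O1) none contains $f$. By (O2), the owner of a blocked vertex is the owner of a vertex of $F$. Hence these sets cover the blocked vertices whose owner is not $a$. If $b>a$, they also cover the tail.

It remains to cover the blocked vertices with owner $a$, and the tail if $b=a$. We work inside $T_a$. The forest path of such a blocked vertex passes through some $g\in F$ with owner $a$. The depth of $g$ is at least $d$, so the blocked vertex lies in $U_Q$, where $Q$ is the heavy path of depth $d$ met by the forest path of $g$. This accounts for at most $k$ sets $U_Q$. The tail is covered by $T_a^{<d}$ and at most one more set $U_Q$ with $Q$ of depth $d$.

The set $T_a^{<d}$ does not contain $f$. Among the sets $U_Q$ with $Q$ of depth $d$, only $U_{Q_f}$ contains $f$, and we replace it by $P$ and $U_{Q_f}\setminus P$. In total we have used $P$ and at most $k+1+(k+1)=2k+2$ sets of $\cS$, none containing $f$.
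\end{proof}

\subsection{The labeling}

The following information answers the queries with $F=\emptyset$.

\stored{For every scale and every forest containing $v$, the vertex $v$ stores the position of its root and the length of its forest path. If $v$ is a target, it also stores its own position, paired with $0$.}

When $F=\emptyset$ we return the pairs stored by $s$. They satisfy (S1). By Claim~\ref{cl:confine}(i), and by the last pair if $s=p_j$, they satisfy (S2) with stretch $1+\delta=\beta_0$. This completes the case $k=0$, with $B_0=\lambda^{O(1)}$.

For $k\ge1$, apply Lemma~\ref{lem:bypass} to the families $\cS$ and $\cP$ of this section, obtaining $\cZ$ and $\Pi$. For each $Z\in\cZ$, construct both labelings of $G[Z]$ for $k-1$ failures. The targets of $G[Z]$ are the targets that lie in $Z$, with their original positions.

\stored{For every $u\in\{v\}\cup\Pi(v)$ and every $Z\in\cZ$ containing $u$, the vertex $v$ stores the identity of $u$ and the primary and secondary labels of $u$ in $G[Z]$.}

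Given $s$ and a nonempty $F$, build the sketch graph on $(\{s\}\cup\Pi(F))\setminus F$ as in Section~\ref{sec:onP}. For every sketch vertex $u$ at finite distance $x_u$ from $s$ in this graph, and every usable $Z$ containing $u$, query the secondary labeling of $G[Z]$ with $u$ and $F\cap Z$. For each returned pair $(i,\ell)$, list $(i,x_u+\ell)$. If $s$ is a target, also list its position paired with $0$. Property (S1) follows from (K1) and from (S1) for $G[Z]$.

To verify (S2), let $p_j\ne s$ be reachable from $s$ in $\GF$. Claim~\ref{cl:confine}(ii) gives a path $R$ to which Lemma~\ref{lem:bypass} applies. Since $P$ is $D$-short and $D\le\dist_{\GF}(s,p_j)$, the resulting paths satisfy
\[
\sum_{y=1}^r|R_y|\le\big((1+\delta)^2+\delta\big)\dist_{\GF}(s,p_j)\le(1+\delta)^3\dist_{\GF}(s,p_j).
\]
Let $u$ be the first vertex of $R_r$. It is a sketch vertex, and (K2) gives $x_u\le\alpha_{k-1}\sum_{y<r}|R_y|$. The path $R_r$ lies in a usable set $Z$ and ends at a target with position at most $j$. By (S2) for $G[Z]$, the query with $u$ returns a pair $(i,\ell)$ with $i\le j$ and $\ell\le\beta_{k-1}|R_r|\le\alpha_{k-1}|R_r|$. Therefore
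\[
x_u+\ell\le\alpha_{k-1}(1+\delta)^3\dist_{\GF}(s,p_j)=\beta_k\dist_{\GF}(s,p_j).
\]

Counting stored labels and recursive queries gives
\begin{equation}\label{eq:B}
B_k\le\lambda^{O(kq)}(A_{k-1}+B_{k-1})\qquad(k\ge1).
\end{equation}
By~\eqref{eq:A} and~\eqref{eq:B}, both costs are $\lambda^{O(1)}$ for $k=0$, and their maximum grows by a factor of at most $\lambda^{O(kq)}$ with each additional failure. Hence they are $\lambda^{O(1+k^2q)}$. This proves Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:bypass}.

\section{When a Failed Vertex Lies on a Known Path}\label{sec:known}

It remains to prove Lemma~\ref{lem:bypass}. The difficulty is that $R$ may visit $P$ many times, moving backwards along it and coming arbitrarily close to the failed vertices. We cut $R$ so that each part visits only $O(kq)$ intervals from a fixed family.

\subsection{An auxiliary procedure}

The \emph{intervals} of a path $P$ are defined by repeated halving. The path itself is an interval, and the vertex sequence of each interval with at least two vertices is split into two \emph{halves}, whose sizes differ by at most one and which are again intervals. Every vertex of $P$ lies in at most $L$ intervals.

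Let $F$ be a set of at most $k$ vertices that meets $P$. A \emph{block} is a maximal interval that avoids $F$. The blocks partition $P\setminus F$. Every block is a half of an interval containing a vertex of $F$, and such an interval has at most one half that is a block. So there are at most $kL$ blocks. A \emph{segment} is a maximal subpath of $P$ that avoids $F$. There are at most $k+1$ segments, and each is a union of consecutive blocks.

\begin{claim}\label{cl:reroute}
Let $R$ be an $s$-to-$t$ path in $\GF$. There are paths $R_1,\dots,R_r$, using only vertices of $R$ and of $P\setminus F$, whose concatenation is an $s$-to-$t$ walk, such that:
\begin{enumerate}[(i)]
\item for $i<r$, the last vertex of $R_i$ is an end of a block;
\item each $R_i$ meets at most $(q+1)(k+2)$ blocks;
\item $\sum_i|R_i|\le(1+\delta)|R|+(2kL+1)|P|$.
\end{enumerate}
\end{claim}

\begin{proof}
Partition the vertex sequence of $R$ into consecutive subpaths $J_1,\dots,J_{m+1}$, called \emph{windows}, as follows. While the remaining part of $R$ meets at least $k+2$ blocks, the next window is its shortest prefix that meets $k+2$ blocks. The last window $J_{m+1}$ is what remains, and may be empty. Thus every window meets at most $k+2$ blocks.

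For $i\le m$, the window $J_i$ meets two blocks of the same segment. Choose vertices $u_i,v_i\in J_i$ in these two blocks, with $u_i$ before $v_i$ \emph{on $P$}. They may occur in either order on $R$. The path $P[u_i,v_i]$ avoids $F$. It contains the last vertex of the block of $u_i$ and the first vertex of the block of $v_i$.

Among the $q$ residue classes modulo $q$, choose one for which the windows $J_i$ with $i\le m$ in that class have total length at most $|R|/q$. Let $i_1<\dots<i_e$ be their indices. If there are none, then $m<q$, and $R$ itself satisfies the claim. Otherwise, form the walk
\[
R'=R[s,u_{i_1}]\;P[u_{i_1},v_{i_1}]\;R[v_{i_1},u_{i_2}]\;P[u_{i_2},v_{i_2}]\;\cdots\;P[u_{i_e},v_{i_e}]\;R[v_{i_e},t].
\]
The subpaths of $R$ in this expression are well defined, because the windows are disjoint and occur in order. Together they use each edge of $R$ at most twice, and they use an edge twice only if it lies in a chosen window. Define the \emph{reduced length} of a walk to be its length when the edges of $P$ are counted as zero. The reduced length of $R'$ is then at most $(1+\delta)|R|$.

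Cut $R'$ at every block end on the inserted paths $P[u_i,v_i]$. A resulting part that lies inside an inserted path meets at most two blocks. Any other part consists of one of the displayed subpaths of $R$, possibly preceded by a portion of the block of its first vertex and possibly followed by a portion of the block of its last vertex. That subpath of $R$ lies in at most $q+1$ consecutive windows, since $i_1\le q$, consecutive chosen indices differ by $q$, and $m+1\le i_e+q$. Hence every part meets at most $(q+1)(k+2)$ blocks.

Whenever two cuts occur at the same vertex, delete all the parts between them. There are at most $2kL$ block ends, so at most $2kL+1$ parts remain. Finally, turn each part into a path by removing closed subwalks. These operations preserve (i) and (ii), and do not increase the reduced length. A path uses each edge of $P$ at most once, so its length exceeds its reduced length by at most $|P|$. This proves (iii).
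\end{proof}

\subsection{The subgraphs and the portals}

Each path given by Claim~\ref{cl:reroute} will be covered by a few sets that omit $f$. There are too many unions of such sets to label them all. The next claim provides a small family that can be used instead.

\begin{claim}\label{cl:hash}
Let $\cM$ be a family of vertex sets of overlap at most $\Delta$, and let $c,\Delta\ge1$ be integers. There is a family $\cZ$ of $(2c\Delta\log(n\Delta))^{O(c)}$ vertex sets with the following property. For every vertex $f$, and any $c$ or fewer members of $\cM$ that do not contain $f$, some $Z\in\cZ$ contains all these members and does not contain $f$.
\end{claim}

\begin{proof}
There are at most $n\Delta$ nonempty members. Give them distinct numbers in $\{1,\dots,n\Delta\}$, and let $\tau=\lceil c\Delta\log(n\Delta)\rceil+1$. For each prime $p$ among the first $\tau$ primes, and each set $Y$ of at most $c$ residues modulo $p$, put in $\cZ$ the union of all members whose numbers have residues in $Y$. These primes are at most $\tau^{O(1)}$, so $|\cZ|\le\tau^{O(c)}$.

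Given $f$ and the chosen members, multiply the absolute differences between the number of a chosen member and the number of a member containing $f$, over all such pairs. The product is a positive integer that is at most $(n\Delta)^{c\Delta}$, so it has fewer than $\tau$ prime divisors. Take one of the first $\tau$ primes that does not divide it, and let $Y$ consist of the residues of the chosen members. The corresponding union contains the chosen members. No member containing $f$ contributes to it.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bypass}]
For every $P\in\cP$ containing $v$, and every interval of $P$ that contains $v$ and has at least two vertices, put the ends of both halves of that interval in $\Pi(v)$. Then $|\Pi(v)|\le\lambda^{O(1)}$.

Let $\cM$ consist of the sets of $\cS$ and of all intervals of all paths of $\cP$. Its overlap is $\lambda^{O(1)}$. Apply Claim~\ref{cl:hash} with
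\[
c=(q+1)(k+2)+2k+2=O(kq)
\]
to obtain a family $\cZ$ of $\lambda^{O(kq)}$ sets.

Given $F$, $f$, $P$ and $R$ as in the lemma, take the paths $R_1,\dots,R_r$ from Claim~\ref{cl:reroute}. They lie in $\GF$ and satisfy (iii). Every block is a half of an interval containing some $g\in F$, so its ends belong to $\Pi(g)$. This gives (i).

The vertices of $R_i$ on $P$ are covered by at most $(q+1)(k+2)$ blocks. Its other vertices belong to $R$, and are covered by the at most $2k+2$ given sets of $\cS$. Thus $R_i$ is covered by at most $c$ members of $\cM$, none of which contains $f$. Claim~\ref{cl:hash} now gives (ii).
\end{proof}

This completes the proof of Theorem~\ref{thm:main}. All the steps are constructive and deterministic. In each recursive instance we compute at most $(n+1)^{k+2}$ replacement paths, and the remaining work is polynomial in this number and in $\lambda^{1+kq}$. Every nonempty instance contributes to the label of some vertex, so there are at most $n\lambda^{O(1+k^2q)}$ instances. The total construction time is therefore $n^{O(k+1)}\lambda^{O(1+k^2q)}$.

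\begin{thebibliography}{99}
\small

\bibitem{ACG} I.~Abraham, S.~Chechik, and C.~Gavoille. Fully dynamic approximate distance oracles for planar graphs via forbidden-set distance labels. In \emph{STOC}, 2012.

\bibitem{AG} I.~Abraham and C.~Gavoille. Object location using path separators. In \emph{PODC}, 2006.

\bibitem{AST} N.~Alon, P.~Seymour, and R.~Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.}, 3(4), 1990.

\bibitem{BCGMW} A.~Bar-Natan, P.~Charalampopoulos, P.~Gawrychowski, S.~Mozes, and O.~Weimann. Fault-tolerant distance labeling for planar graphs. \emph{Theoret. Comput. Sci.}, 2022. arXiv:2102.07154.

\bibitem{BLM} S.~Baswana, U.~Lath, and A.~S. Mehta. Single source distance oracle for planar digraphs avoiding a failed node or link. In \emph{SODA}, 2012.

\bibitem{Bernstein} A.~Bernstein. A nearly optimal algorithm for approximating replacement paths and $k$ shortest simple paths in general graphs. In \emph{SODA}, 2010.

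\bibitem{Boneh} I.~Boneh, S.~Chechik, S.~Golan, S.~Mozes, and O.~Weimann. \~Optimal fault-tolerant labeling for reachability and approximate distances in directed planar graphs. In \emph{STOC}, 2025. arXiv:2503.18474.

\bibitem{CMT} P.~Charalampopoulos, S.~Mozes, and B.~Tebeka. Exact distance oracles for planar graphs with failing vertices. \emph{ACM Trans. Algorithms}, 2022.

\bibitem{CMW} S.~Chechik, S.~Mozes, and O.~Weimann. \~Optimal fault-tolerant reachability labeling in planar graphs. arXiv:2307.07222, 2023.

\bibitem{Fenwick} P.~M. Fenwick. A new data structure for cumulative frequency tables. \emph{Software: Practice and Experience}, 24(3), 1994.

\bibitem{FKLL} A.~Filtser, N.~Karol, H.~Le, and F.~Lehner. Induced-minor-free graphs admit a star-based separator of size $\tilde O(\sqrt n)$. arXiv:2611.11513, 2026.

\bibitem{HLRS} B.~Haeupler, Y.~Long, A.~Roeyskoe, and T.~Saranurak. A constant-approximation distance labeling scheme under polynomially many edge failures. arXiv:2604.01829, 2026.

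\bibitem{HRT} J.~Holm, E.~Rotenberg, and M.~Thorup. Planar reachability in linear space and constant time. In \emph{FOCS}, 2015.

\bibitem{IKP} G.~F. Italiano, A.~Karczmarz, and N.~Parotsidis. Planar reachability under single vertex or edge failures. In \emph{SODA}, 2021.

\bibitem{KW} A.~Karczmarz and M.~W{\l}odarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473, 2026.

\bibitem{KZ} A.~Karczmarz and D.~W. Zheng. Subquadratic algorithms in minor-free digraphs: (weighted) distance oracles, decremental reachability, and more. In \emph{SODA}, 2025.

\bibitem{KP} Karthik C.~S. and M.~Parter. Deterministic replacement path covering. In \emph{SODA}, 2021.

\bibitem{LW} H.~Le and C.~Wulff-Nilsen. VC set systems in minor-free (di)graphs and applications. In \emph{SODA}, 2024.

\bibitem{Long} Y.~Long. Vertex-failure distance oracles and labeling schemes: compact and constant-approximate. arXiv:2610.02016, 2026.

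\bibitem{PRS} S.~Plotkin, S.~Rao, and W.~D. Smith. Shallow excluded minors and improved graph decompositions. In \emph{SODA}, 1994.

\bibitem{ST} D.~D. Sleator and R.~E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.}, 26(3), 1983.

\bibitem{Thorup} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J. ACM}, 51(6), 2004.

\bibitem{WY} O.~Weimann and R.~Yuster. Replacement paths and distance sensitivity oracles via fast matrix multiplication. \emph{ACM Trans. Algorithms}, 9(2), 2013.

\end{thebibliography}

\end{document}
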